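\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bv}{\bm{v}}
\newcommand{\be}{\bm{e}}
\newcommand{\bh}{\bm{h}}
\newcommand{\bxi}{\bm{\xi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
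\renewcommand{\Re}{\operatorname{Re}}

\title[Sharp decorrelation transition in the Wigner minor process]{Sharp decorrelation transition and the law of eigenvector overlaps in the Wigner minor process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the joint limit law of the top eigenvalues of an $N\times N$ Wigner matrix, those of its minor of size $N-k$, and the overlaps of the corresponding eigenvectors, in each of the cases $kN^{-2/3}\to0$, $kN^{-2/3}\to\alpha\in(0,\infty)$ and $kN^{-2/3}\to\infty$. In the critical case the overlaps converge to the solution of an eigenvector flow driven by the Airy$_\beta$ line ensemble. This confirms the universality predicted by Bao, Cipolloni, Erd\H{o}s, Henheik and Kolupaiev. In the supercritical case the squared overlaps are independent $\chi^2$ variables of size $N^2/k^3$, the cube of the previously known bound. We also extend the eigenvector transition towards the bulk, and show that individual eigenvalues of the Gaussian ensembles decorrelate there much later than predicted.
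\end{abstract}

\maketitle

\section{Introduction}

The top eigenvalue of a Wigner matrix and its eigenvector hardly change when one row and column are removed, but they are completely renewed when half of the rows and columns are removed. Bao, Cipolloni, Erd\H{o}s, Henheik and Kolupaiev \cite{BCEHK} located the crossover up to a small power of the dimension and named it the \emph{decorrelation transition}. We show that this transition is sharp, and we identify the law of the eigenvector overlaps below, at and above it.

\subsection{Model and results}
Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) Wigner matrix, and let $H^{(\ell)}$ be its lower-right $\ell\times\ell$ corner. Write $\lambda_1^{(\ell)}\ge\dots\ge\lambda_\ell^{(\ell)}$ for the eigenvalues of $H^{(\ell)}$ and $\bw_i^{(\ell)}$ for orthonormal eigenvectors. Vectors and matrices of level $\ell$ are always extended by zeros to dimension $N$. We compare the levels $N$ and $n=N-k$, and set
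\[
O_{ij}:=\big\langle \bw_i^{(N)},\bw_j^{(n)}\big\rangle .
\]

The main results of \cite{BCEHK} are as follows. For $N^{2/3+\varepsilon}\le k\le N^{1-\varepsilon}$ the top eigenvalues are asymptotically independent and $|O_{11}|^2\prec N^{2/3}/k$. For $k=\lfloor\alpha N^{2/3}\rfloor$ the joint eigenvalue statistics are universal. For $1\ll k\le N^{2/3-\varepsilon}$ the difference of the top eigenvalues is Gaussian and $1-|O_{11}|\le kN^{-2/3+\delta}$ with probability tending to one. It is predicted in \cite[Section 2.1.2]{BCEHK} that the critical overlap has a nontrivial universal law, for which no candidate was known. We prove the following.

\begin{itemize}
\item[(i)] \emph{Supercritical regime} (Theorems \ref{thm:bound} and \ref{thm:super}). The bound $|O_{ij}|^2\prec N^2/k^3$ holds for all $i,j,k$. If $k/N^{2/3}\to\infty$ and $n\to\infty$, however slowly, then the top eigenvalues of the two levels and the overlaps are all asymptotically independent, and $k^3N^{-2}|O_{ij}|^2$ is asymptotically an explicit multiple of a $\chi^2$ variable. In particular the bound is optimal.
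\item[(ii)] \emph{Critical regime} (Theorem \ref{thm:crit}). If $k/N^{2/3}\to\alpha$, then $|O_{ij}|^2$ converges in law to $|U_{ij}(\alpha)|^2$, where $U$ is an eigenvector flow driven by the Airy$_\beta$ line ensemble. This law has support $[0,1]$, and we compute its mean.
\item[(iii)] \emph{Subcritical regime} (Theorem \ref{thm:sub}). The central limit theorem for the eigenvalue differences holds in the whole range $1\ll k\ll N^{2/3}$, and $N^{2/3}k^{-1}(1-|O_{ii}|^2)$ has an explicit limit law.
\end{itemize}

For $i\sim N^a$ with $0<a<1$, a transition at $k\sim N^{2(1-a)/3}$ is predicted in \cite[Section 2.2]{BCEHK}. We prove it for eigenvectors (Theorems \ref{thm:bound} and \ref{thm:interm}). For the independence of individual eigenvalues the prediction fails: in the Gaussian ensembles they remain correlated up to $k\sim N^{(2+a)/3}$ (Theorem \ref{thm:log}).

\subsection{Related works}

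\subsubsection{Eigenvalues of minors}
Forrester and Nagao \cite{FN} computed the critical edge limit for GUE. Sodin \cite{Sod} obtained the multi-level edge limit for a class of Wigner matrices by the moment method. Gorin, Xu and Zhang \cite{GXZ} showed that the Gaussian $\beta$ corners process and Dyson Brownian motion both converge to the Airy$_\beta$ line ensemble; see also \cite{HZ}. We use their theorem, and we do not claim the eigenvalue marginal in Theorem \ref{thm:crit} as new. Bounded $k$ was treated by Huang \cite{Hua}. Correlation and decorrelation estimates for tail events are proved in \cite{LFL} and, for Gaussian $\beta$ corners, by Bao and Xu \cite{BX}; these estimates also stay a power of $N$ away from $N^{2/3}$. The logarithmic correlations in Theorem \ref{thm:log} reflect the Gaussian free field found on other scales in \cite{Bor,GZ}.

\subsubsection{Eigenvectors of minors}
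Attal and Allez \cite{AA} computed the mean squared overlaps of Gaussian matrices for $k$ proportional to $N$. Their profile is the right-hand side of \eqref{eq:profile} below. Barbe, De Bruyne and Allez \cite{BDA} studied bounded $k$ and found that one step rotates the top eigenvectors by a random angle of order $N^{-1/3}$. Our critical flow is the composition of $\alpha N^{2/3}$ such rotations.

\subsubsection{Noise sensitivity}
Eigenvectors also decorrelate under Gaussian noise \cite{Cha} and under resampling of entries \cite{BLZ,ZK}. Our formula for the mean critical overlap comes from the covariance identity used in \cite{Cha}.

\subsection{Ideas of the proofs}
We treat the level $\ell$ as time. If the spectral parameter is moved suitably with $\ell$, the resolvent of $H^{(\ell)}$ is a martingale up to a small error. This is a discrete form of the method of characteristics \cite{HL,SW,Bou}, and it needs no Gaussian component. Tested against an eigenvector of the minor, it gives the optimal overlap bound. Read in Hilbert--Schmidt norm, it gives the subcritical results. Unlike the martingale argument for eigenvalues in \cite{BCEHK}, it does not have to propagate level repulsion from one level to the next.

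The optimal bound allows us to replace the $k$ removed rows by Gaussian ones without changing the overlaps on their own small scale. This is a two-moment comparison in the spirit of \cite{EYY,KY}. In the supercritical regime we then take a Schur complement with respect to finitely many eigenvectors of the minor. It expresses the overlaps as linear functions of Gaussian variables. It also shows that the top eigenvalues of $H$ barely move when the spectrum of the minor is resampled. A related resampling is used in \cite{BX}.

In the critical regime we reduce to the Gaussian ensembles. Given all eigenvalues, the overlap matrix is a product of independent matrices, and the products of their finite corners converge to a linear stochastic differential equation. The main point is that no mass escapes to high indices. We prove this with a Lyapunov function supplied by the same resolvent identity.

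\subsection{Organization of the paper}
The results are stated in Section \ref{sec:main}. Section \ref{sec:bound} proves the overlap bound. Sections \ref{sec:super} and \ref{sec:crit} treat the supercritical and critical regimes, using two comparison results proved in Section \ref{sec:GFT}. Section \ref{sec:sub} treats the subcritical regime, and Section \ref{sec:log} proves Theorem \ref{thm:log}. The appendix contains two facts on the Gaussian ensembles.

\subsection*{Notations}
We write $f\lesssim g$ for $f\le Cg$, $f\sim g$ for $f\lesssim g\lesssim f$, and $f\ll g$ for $f/g\to0$, and we set $[r]=\{1,\dots,r\}$. Scalar products are antilinear in the first argument. The norm in $L^p(\PP)$ is $\|\cdot\|_p$, and $\|A\|_\HS^2=\Tr A^*A$. An event holds with very high probability (w.v.h.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le N^\delta Y$ w.v.h.p.\ for every $\delta>0$, uniformly in all parameters. We write $X=O_\PP(Y)$ if $X/Y$ is tight, and $X=o_\PP(Y)$ if $X/Y\to0$ in probability. For infinite arrays, $\Rightarrow$ means joint convergence in law of any finitely many entries.

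\section{Main results}\label{sec:main}

Throughout, a Wigner matrix is a matrix satisfying the following assumption. It includes the matrices of \cite{BCEHK}.

\begin{assumption}\label{ass}
The entries $h_{ab}$, $a\le b$, of $H=H^*$ are independent and centered, and $\E|\sqrt Nh_{ab}|^p\le C_p$ for every $p$. Moreover $1\le N\E h_{aa}^2\le2$, and for $a\ne b$ we have $\E|h_{ab}|^2=1/N$ and, if $\beta=2$, also $\E h_{ab}^2=0$.
\end{assumption}

GOE and GUE are the Gaussian cases with $\E h_{aa}^2=2/(\beta N)$. For $1\le k<N$ put
\[
n=N-k,\qquad t=\frac kN,\qquad q=\sqrt{\frac nN},\qquad
x_i^{(\ell)}=N^{1/2}\ell^{1/6}\Big(\lambda_i^{(\ell)}-2\sqrt{\ell/N}\Big).
\]
Let $\rho_{sc}$ be the semicircle density on $[-2,2]$. The classical locations are
\[
\gamma_j^{(\ell)}=2\sqrt{\ell/N}\cos\theta_j^{(\ell)},\qquad\text{where}\quad
\int_{2\cos\theta_j^{(\ell)}}^2\rho_{sc}=\frac{j-1/2}{\ell},\quad \theta_j^{(\ell)}\in(0,\pi).
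\]
We often omit the superscript $(N)$. We also set
\[
\hat\imath=i\wedge(N+1-i),\qquad \rho_i=(\hat\imath/N)^{1/3}\sim\sin\theta_i,\qquad \Delta_i=(N\rho_i)^{-1}.
\]

Let $H_u$ be the stationary Ornstein--Uhlenbeck process with GOE/GUE marginals whose entries have correlation $\ee^{-u/2}$ at time lag $u$. The \emph{Airy$_\beta$ line ensemble} $(\cA_i(s))_{i\ge1,s\in\R}$ is the limit in law of $N^{2/3}(\lambda_i(H_{sN^{-1/3}})-2)$, locally uniformly in $s$ \cite[Theorem 1.2]{HZ}. It is continuous, stationary and reversible. Its marginal $\cA_i:=\cA_i(0)$ is the Airy$_\beta$ point process.

\subsection{Main results: Limit laws at the edge}

\subsubsection{Supercritical regime}
Our first result holds in the entire spectrum.

\begin{theorem}[Optimal overlap bound]\label{thm:bound}
Uniformly in $1\le k<N$, $i\in[N]$ and $j\in[n]$,
\begin{equation}\label{eq:bound}
|O_{ij}|^2\prec\frac{N^2}{k^3}\wedge\frac1{k\rho_i^2}.
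\end{equation}
If $k\rho_i^2\ge1$, then with $\theta=\theta_i^{(N)}$ and $\phi=\theta_j^{(n)}$ we have more precisely
\begin{equation}\label{eq:profile}
|O_{ij}|^2\prec\frac1N\,\frac{1-q^2}{|1-q\ee^{\ii(\theta-\phi)}|^2\,|1-q\ee^{\ii(\theta+\phi)}|^2}.
\end{equation}
\end{theorem}

At $\theta=\phi=0$ the right-hand side of \eqref{eq:profile} equals
\begin{equation}\label{eq:sigma}
\sigma^2:=\frac{t}{N(1-q)^4}=(1+q)^4\,\frac{N^2}{k^3}.
\end{equation}

\begin{theorem}[Supercritical regime: Independence and Gaussian overlaps]\label{thm:super}
If $k/N^{2/3}\to\infty$ and $n\to\infty$, then
\[
\big(x_i^{(N)},\,x_j^{(n)},\,\sigma^{-2}|O_{ij}|^2\big)_{i,j\ge1}\ \Rightarrow\ \big(\cA_i,\,\cA_j',\,|Z_{ij}|^2\big)_{i,j\ge1}.
\]
Here $\cA,\cA'$ are Airy$_\beta$ point processes, the $Z_{ij}$ are standard real $(\beta=1)$ or complex $(\beta=2)$ Gaussian variables, and all of these are independent.
\end{theorem}

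\subsubsection{Critical regime}
Let $B_{il}=\overline{B_{li}}$, $i<l$, be independent real ($\beta=1$) or complex ($\beta=2$) Brownian motions with $\E|B_{il}(s)|^2=s$, independent of the line ensemble. By Lemma \ref{lem:nocoll} the lines do not meet, and
\[
V_i(s):=\sum_{l\ne i}\big(\cA_i(s)-\cA_l(s)\big)^{-2}
\]
is locally integrable. Hence, for each $r$, the linear It\^o equation
\begin{equation}\label{eq:flow}
\dif U^{[r]}_{ij}=\sum_{l\in[r]\setminus\{i\}}\frac{\dif B_{il}(s)}{\cA_i(s)-\cA_l(s)}\,U^{[r]}_{lj}-\frac12V_i(s)\,U^{[r]}_{ij}\,\dif s,\qquad U^{[r]}_{ij}(0)=\delta_{ij},\quad i,j\in[r],
\end{equation}
has a unique solution. We set $U^{[r]}_{ij}=0$ for other indices. Equation \eqref{eq:flow} is a truncated edge version of the Dyson eigenvector flow, for which see \cite{BY}.

\begin{theorem}[Critical regime: Universal overlap law]\label{thm:crit}
Let $\alpha\in(0,\infty)$.
\begin{itemize}
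\item[(a)] \textnormal{[Construction]} For each $j$, the column $(U_{ij}^{[r]}(\alpha))_{i\ge1}$ converges in $L^2(\PP;\ell^2)$, as $r\to\infty$, to a unit vector $(U_{ij}(\alpha))_{i\ge1}$.
\item[(b)] \textnormal{[Universality]} If $k/N^{2/3}\to\alpha$, then
\[
\big(x_i^{(N)},\,x_j^{(n)},\,|O_{ij}|^2\big)_{i,j\ge1}\ \Rightarrow\ \big(\cA_i(\alpha),\,\cA_j(0),\,|U_{ij}(\alpha)|^2\big)_{i,j\ge1}.
\]
\item[(c)] \textnormal{[Support and mean]} The law of $|U_{ij}(\alpha)|^2$ has support $[0,1]$, and
\begin{equation}\label{eq:mean}
\E|U_{ij}(\alpha)|^2=-\beta\,\frac{\dif}{\dif\alpha}\operatorname{Cov}\big(\cA_i(\alpha),\cA_j(0)\big).
\end{equation}
\end{itemize}
\end{theorem}

For $\beta=2$ the top line is the Airy$_2$ process up to a linear time change. Thus \eqref{eq:mean} expresses the mean of $|U_{11}|^2$ through Fredholm determinants of the extended Airy kernel.

\subsubsection{Subcritical regime}
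Let $\Gamma=\Gamma^*$ be an infinite matrix, independent of $\cA$, with independent centered Gaussian entries on and above the diagonal. The entries above the diagonal are standard real or complex according to $\beta$, and $\E\Gamma_{ii}^2=2/\beta$.

\begin{theorem}[Subcritical regime: Normal fluctuations and the law of the angle]\label{thm:sub}
If $k\to\infty$ and $k/N^{2/3}\to0$, then
\[
\bigg(x_i^{(n)},\ \frac{N(\lambda_i^{(N)}-\lambda_i^{(n)})-k}{\sqrt k},\ \frac{N^{2/3}}{k}\big(1-|O_{ii}|^2\big)\bigg)_{i\ge1}
\Rightarrow
\bigg(\cA_i,\ \Gamma_{ii},\ \sum_{l\ne i}\frac{|\Gamma_{li}|^2}{(\cA_i-\cA_l)^2}\bigg)_{i\ge1}.
\]
\end{theorem}

We do not give rates of convergence in these limit theorems.

\subsection{Extension towards the bulk}
The second bound in \eqref{eq:bound} was announced in \cite[Section 2.2]{BCEHK}. It gives asymptotic orthogonality for $k\ge N^\varepsilon\rho_i^{-2}$. The opposite side was left open there. To treat it we only need the absence of an atypically small gap at the single level $n$:
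\begin{equation}\label{eq:gap}
\PP\Big(\min_{l\ne i}|\lambda_i^{(n)}-\lambda_l^{(n)}|\le N^{-\delta}\Delta_i\Big)\to0\qquad\text{for every }\delta>0 .
\end{equation}
By \cite[Proposition 5.7]{BL} this holds for all $i$ if the variables $\sqrt Nh_{ab}$ have unit variance and uniformly subexponential tails.

\begin{theorem}[Subcritical regime for growing indices]\label{thm:interm}
Fix $\varepsilon>0$. Let $i=i(N)\le N/2$ and $1\le k\le N^{-\varepsilon}(N/i)^{2/3}$, and assume \eqref{eq:gap}. Then $\PP(1-|O_{ii}|^2\le N^\delta k\rho_i^2)\to1$ for every $\delta>0$. If $k\to\infty$, then also
\[
\frac{N(\lambda_i^{(N)}-\lambda_i^{(n)})-k}{\sqrt k}\Rightarrow\cN(0,2/\beta).
\]
\end{theorem}

Beyond this threshold the eigenvalues themselves do not become independent.

\begin{theorem}[Slow decorrelation of intermediate eigenvalues]\label{thm:log}
Let $H$ be GOE or GUE, fix $a,b\in(0,1)$, and let $i=\lfloor N^a\rfloor$ and $k=\lfloor N^b\rfloor$. Put
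\[
\chi_j^{(\ell)}=\sqrt{\frac{\beta N\ell}{\log i}}\,\sin\theta_j^{(\ell)}\,\big(\lambda_j^{(\ell)}-\gamma_j^{(\ell)}\big).
\]
Then $(\chi_i^{(N)},\chi_i^{(n)})$ converges in law to a centered Gaussian vector with unit variances and correlation
\[
\min\Big\{1,\ \Big(\frac{2+a-3b}{3a}\Big)_+\Big\}.
\]
\end{theorem}

The correlation starts to decrease at $b=2(1-a)/3$ and vanishes only at $b=(2+a)/3$. We do not prove Theorem \ref{thm:log} for non-Gaussian entries.

\section{Eigenvector overlaps: Proof of Theorem \ref{thm:bound}}\label{sec:bound}

\subsection{Preliminaries}
Let $G(z)=(H-z)^{-1}$, and let $m(z)$ be the Stieltjes transform of $\rho_{sc}$, so that $1/m=-z-m$ and $|m|\le1$. We use the local semicircle law, rigidity and isotropic delocalization \cite{EKYY,BEKYY,HKR}. For bounded $z$ with $\eta=\Im z\ge N^{-1+\varepsilon}$ and deterministic $\bm x$, they state that
\begin{gather}
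\Big|\frac1N\Tr G-m\Big|\prec\frac1{N\eta},\qquad |G_{ab}-m\delta_{ab}|\prec\sqrt{\frac{\Im m}{N\eta}}+\frac1{N\eta},\label{eq:ll}\\
|\lambda_i-\gamma_i|\prec\Delta_i,\qquad |\langle\bm x,\bw_i\rangle|\prec N^{-1/2}\|\bm x\|.\label{eq:rig}
\end{gather}
They also apply to the Wigner matrices $\sqrt{N/\ell}\,H^{(\ell)}$.

Write $H^{(\ell+1)}=H^{(\ell)}+\bh\be^*+\be\bh^*+h\,\be\be^*$, where $\be$ is the new coordinate vector, $h$ is the new diagonal entry and $\bh$ is a vector of level $\ell$. The vector $\bxi=\bxi_\ell:=\sqrt N\bh$ is independent of $H^{(\ell)}$. For deterministic $\bm x$ and $A$ of level $\ell$ we have the standard bounds
\begin{equation}\label{eq:lde}
\|\langle\bm x,\bxi\rangle\|_p\le C_p\|\bm x\|,\qquad\|\bxi^*A\bxi-\Tr A\|_p\le C_p\|A\|_\HS .
\end{equation}

Let $z_\ell$ be points in the upper half plane with $z_{\ell+1}-z_\ell=-\mathfrak m/N$ for a complex number $\mathfrak m$. Put
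\[
G_\ell=(H^{(\ell)}-z_\ell)^{-1},\qquad \wt G_\ell=(H^{(\ell)}-z_{\ell+1})^{-1},\qquad g_\ell=\langle\be,G_{\ell+1}\be\rangle .
\]
The Schur complement formula reads
\begin{equation}\label{eq:schur}
G_{\ell+1}=\wt G_\ell+g_\ell(\be-\wt G_\ell\bh)(\be-\wt G_\ell^*\bh)^*,\qquad -1/g_\ell=z_{\ell+1}-h+\bh^*\wt G_\ell\bh .
\end{equation}
Since $\wt G_\ell-G_\ell=-\frac{\mathfrak m}N\wt G_\ell^2-\frac{\mathfrak m^2}{N^2}G_\ell\wt G_\ell^2$, we obtain our basic identity
\begin{equation}\label{eq:step}
\begin{split}
G_{\ell+1}-G_\ell={}&\mathfrak m\Big[\wt G_\ell\Big(\bh\bh^*-\frac1N\Big)\wt G_\ell-\be\bh^*\wt G_\ell-\wt G_\ell\bh\be^*\Big]\\
&+(g_\ell-\mathfrak m)(\be-\wt G_\ell\bh)(\be-\wt G_\ell^*\bh)^*+\mathfrak m\,\be\be^*-\frac{\mathfrak m^2}{N^2}G_\ell\wt G_\ell^2 .
\end{split}
\end{equation}
The first line has mean zero given $H^{(\ell)}$.

\subsection{A local law relative to the minor}

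\begin{proposition}\label{prop:char}
Fix $\varepsilon>0$. Let $|z|\le10$, $\eta=\Im z>0$ and $\rho=\Im m(z)$, with $N\eta\rho\ge N^\varepsilon$. Let $\bv$ be a unit vector of level $n$ that is a function of $H^{(n)}$, and put $F=\langle\bv,(H^{(n)}-z-tm(z))^{-1}\bv\rangle$. Then, uniformly in $k$ and $z$,
\[
|\langle\bv,G(z)\bv\rangle-F|\prec\frac{\Im F}{\sqrt{N\eta\rho}} .
\]
\end{proposition}

\begin{proof}
Take $\mathfrak m=m(z)$ and
\begin{equation}\label{eq:char}
z_\ell=-\frac1{\mathfrak m}-\frac\ell N\mathfrak m=z+\frac{N-\ell}N\mathfrak m,\qquad \eta_\ell:=\Im z_\ell=\eta+\frac{N-\ell}N\rho\lesssim\rho .
\end{equation}
We claim that
\begin{equation}\label{eq:g}
|g_\ell-\mathfrak m|\prec\Psi_\ell:=\sqrt{\rho/(N\eta_\ell)} .
\end{equation}
With $s=\sqrt{\ell/N}$ we have $m(z_\ell/s)=s\mathfrak m$. For levels above $N/100$, the claim therefore follows from \eqref{eq:ll} and $1/(N\eta_\ell)\le\Psi_\ell$. For $\ell\le N/100$ we have $|z_\ell|\ge0.99$ and, by interlacing, $\|H^{(\ell)}\|\le1/4$ w.v.h.p. Thus $G_\ell$ and the resolvents of all minors of $H^{(\ell)}$ at $z_\ell$ have norm at most $2$. The Schur formula and \eqref{eq:lde} give $1/(G_\ell)_{aa}=-z_\ell-N^{-1}\Tr G_\ell+O_\prec(N^{-1/2})$. Subtracting $1/\mathfrak m=-z_\ell-\ell\mathfrak m/N$, we find
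\[
\max_a|(G_\ell)_{aa}-\mathfrak m|\le\tfrac1{50}\max_a|(G_\ell)_{aa}-\mathfrak m|+O_\prec(N^{-1/2}).
\]
As $N^{-1/2}\lesssim\Psi_\ell$, this proves \eqref{eq:g}.

Let $F_\ell=\langle\bv,G_\ell\bv\rangle$, so that $F_n=F$. Since $|z_{\ell+1}-z_\ell|\le\eta_\ell/2$, we have $\|\wt G_\ell^*\bv\|^2=\|\wt G_\ell\bv\|^2\le4\Im F_\ell/\eta_\ell$. Moreover $\bv\perp\be$. Hence \eqref{eq:step}, \eqref{eq:lde} and \eqref{eq:g} give
\[
F_{\ell+1}-F_\ell=\frac{\Im F_\ell}{N\eta_\ell}\big(M_\ell+O_\prec(\Psi_\ell)\big),
\]
where, given $H^{(\ell)}$, the variable $M_\ell$ is centered and has bounded moments of all orders. Comparison with integrals yields
\begin{equation}\label{eq:sums}
\sum_{\ell<N}\frac1{(N\eta_\ell)^2}\le\frac1{N\eta\rho},\qquad\sum_{\ell<N}\frac{\Psi_\ell}{N\eta_\ell}\le\frac2{\sqrt{N\eta\rho}} .
\end{equation}
Let $\tau$ be the first $\ell\ge n$ with $\Im F_\ell>2\Im F_n$, or $\tau=N$ if there is none. Burkholder's inequality, conditionally on $H^{(n)}$, and \eqref{eq:sums} give $|F_\tau-F_n|\prec(N\eta\rho)^{-1/2}\Im F_n$. In particular $\tau=N$ w.v.h.p.
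\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}
Let $z^0=\gamma_i+tm(\gamma_i+\ii0)=\ee^{\ii\theta}+q^2\ee^{-\ii\theta}$ and
\[
d:=|z^0-\gamma_j^{(n)}|=|1-q\ee^{\ii(\theta-\phi)}|\,|1-q\ee^{\ii(\theta+\phi)}| .
\]
Then $d\ge(1-q)^2\ge t^2/4$ and $d\ge\Im z^0\sim t\rho_i$, so \eqref{eq:profile} implies \eqref{eq:bound}. If $k\rho_i^2<1$, both terms in \eqref{eq:bound} exceed one. It remains to show $|O_{ij}|^2\prec t/(Nd^2)$ when $k\rho_i^2\ge1$, that is, when $\Delta_i\le t\rho_i$.

Take $z=\gamma_i+\ii\eta$ with $\eta=N^{2\varepsilon}\Delta_i$, and let $z_n=z+tm(z)$. Since $\rho\sim\rho_i+\sqrt\eta$, $\Delta_i\le\rho_i^2$ and $m$ is $\frac12$-H\"older continuous,
\begin{equation}\label{eq:zn}
|z_n-z^0|\lesssim\eta+t\rho=\Im z_n\lesssim N^{2\varepsilon}t\rho_i .
\end{equation}
We check that $|\lambda_j^{(n)}-\gamma_j^{(n)}|\le\eta+d/2$ w.v.h.p. If $n\le N/2$, then $d\gtrsim1$ while the left side is $o(1)$; this follows from rigidity for $n\ge N^{1/4}$ and from $|h_{ab}|\prec N^{-1/2}$ otherwise. Let $n>N/2$. If $\sin\phi\ge\frac12\sin\theta$ or $\hat\imath\le N^{3\varepsilon}$, then the left side is at most $\eta$ by rigidity. In the remaining case it is at most $N^{-2/3+\varepsilon}$, whereas
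\[
d\ge2q|\cos\theta-\cos\phi|\gtrsim\sin^2\theta\gtrsim N^{-2/3+2\varepsilon}.
\]

Together with \eqref{eq:zn} and $\eta\le\Im z_n\le|\lambda_j^{(n)}-z_n|$, this shows $d\lesssim|\lambda_j^{(n)}-z_n|$. Now use $|\lambda_i-\gamma_i|\le\eta$ and Proposition \ref{prop:char} with $\bv=\bw_j^{(n)}$. We obtain, w.v.h.p.,
\[
|O_{ij}|^2\le2\eta\Im\langle\bv,G(z)\bv\rangle\le\frac{4\eta\Im z_n}{|\lambda_j^{(n)}-z_n|^2}\lesssim N^{4\varepsilon}\frac t{Nd^2}.
\]
Since $\varepsilon>0$ is arbitrary, the theorem follows.\qed

\section{Supercritical regime: Proof of Theorem \ref{thm:super}}\label{sec:super}

\subsection{Two comparison results}
Let $H^\circ$ be obtained from $H$ by replacing all entries outside $H^{(n)}$ with those of an independent GOE/GUE matrix. It is again a Wigner matrix. The next two propositions are proved in Section \ref{sec:GFT}.

\begin{proposition}[Gaussian rows]\label{prop:rows}
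Let $n\to\infty$. If the array $(x_i^{(N)},x_j^{(n)},\sigma^{-2}|O_{ij}|^2)_{i,j\ge1}$ converges in law for $H^\circ$, then it converges to the same limit for $H$.
\end{proposition}

\begin{proposition}[Coupling of spectra and rigidity without loss]\label{prop:couple}
There is $c>0$ such that a Wigner matrix can be coupled to a GOE/GUE matrix with eigenvalues $\lambda_j'$ so that $\PP(\max_j|\lambda_j-\lambda_j'|>N^{-2/3-c})\le N^{-c}$ for large $N$. Moreover,
\[
\mathcal D_r:=N^{2/3}\max_{\hat\jmath\ge r}|\lambda_j-\gamma_j|\qquad\text{satisfies}\qquad\limsup_{N\to\infty}\|\mathcal D_r\|_p\le C_pr^{-1/5}.
\]
\end{proposition}

The first statement contains the known convergence $(x_i)\Rightarrow(\cA_i)$. In particular, $x_i$ and $(x_i-x_{i+1})^{-1}$ are tight for fixed $i$. Now let $z=2+N^{-2/3}\zeta$ with $|\Re\zeta|\lesssim1\lesssim\Im\zeta$. Then $|\gamma_j-z|\lesssim(1+\mathcal D_1)|\lambda_j-z|$ and $N^{2/3}|\gamma_j-z|\gtrsim j^{2/3}$. Comparing $\lambda_j$ with $\gamma_j$ term by term, and using $|m(z)+1|\lesssim|z-2|^{1/2}$, we get
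\begin{equation}\label{eq:noloss}
\sum_{j\ge r}\frac1{|x_j-\zeta|^2}\lesssim\frac{(1+\mathcal D_1)^2}{r^{1/3}},\qquad
\Big|\frac1N\Tr G(z)+1\Big|\lesssim\frac{(1+\mathcal D_1)^2+|\zeta|^{1/2}}{N^{1/3}} .
\end{equation}

For $\mu\in\R^n$ let $H(\mu)$ be the matrix with the Gaussian entries of $H^\circ$ and with lower-right corner $\operatorname{diag}(\mu)$. Let $\bv_j$ be the coordinate vector corresponding to $\mu_j$. From now on $\mu_j=\lambda_j^{(n)}$. By the rotation invariance of the Gaussian rows, the eigenvalues and squared overlaps of $H^\circ$ have the same joint law as those of $H(\mu)$, for which $O_{ij}=\langle\bw_i,\bv_j\rangle$.

By Proposition \ref{prop:rows} it suffices to prove Theorem \ref{thm:super} for $H:=H(\mu)$. Let $\mu'$ be the spectrum of the $n\times n$ corner of an independent $N\times N$ GOE/GUE matrix, and put $H':=H(\mu')$. Primes will refer to $H'$. Let $P$ be the projection onto the first $k$ coordinates. Then $H'$ is independent of $\mu$, and it is conjugate to a GOE/GUE matrix by a unitary commuting with $P$. Recall that $t\gg N^{-1/3}$.

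\subsection{Step 1: Estimates at a real spectral parameter}
Put $\delta_n=N^{-1/2}n^{-1/6}$ and
\[
D_r=\delta_n^{-1}\max_{r\le j\le n+1-r}|\mu_j-\mu_j'| .
\]
Proposition \ref{prop:couple} in dimension $n$ gives $\limsup_N\E D_r\lesssim r^{-1/5}$. Fix a large $L$ and set
\[
E=2+LN^{-2/3},\qquad K=E-H,\qquad K'=E-H' .
\]
All estimates below are made on the event $\{x_1'\le L/2,\ D_1\le L/8\}$. Its probability is arbitrarily close to one for large $L$, so this restriction is harmless. On this event $K'\ge LN^{-2/3}/2$. From \eqref{eq:noloss} at $\zeta=\ii$ and the resolvent identity,
\[
\Tr K'^{-2}=O_\PP(N^{4/3}),\qquad N^{-1}\Tr K'^{-1}=1+O_\PP(N^{-1/3}).
\]
The eigenvectors of GOE/GUE are Haar distributed and independent of the eigenvalues. Given the eigenvalues of $H'$, the variable $\langle\bw_i',(P-t)\bw_l'\rangle$ thus has second moment $O(t(1-t)/N)$, and it is centered for $i=l$. Taking conditional expectations, we obtain
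\begin{equation}\label{eq:haar}
\begin{gathered}
\Theta:=\|K'^{-1/2}(P-t)K'^{-1/2}\|_\HS=O_\PP(\sqrt{tn}),\qquad\Tr PK'^{-2}=O_\PP(tN^{4/3}),\\
N^{-1}\Tr PK'^{-1}=t+O_\PP\big(tN^{-1/3}+\sqrt{t/N}\big)=t+o_\PP(t^2).
\end{gathered}
\end{equation}
In particular $\Theta=o_\PP(tN^{2/3})$, and
\begin{equation}\label{eq:PKP}
\|PK'^{-1}P\|_\HS=\|K'^{-1/2}PK'^{-1/2}\|_\HS\le t\|K'^{-1}\|_\HS+\Theta=O_\PP(tN^{2/3}).
\end{equation}

We transfer these bounds to $K$. We have $1-P\le(1-t)+\Theta K'$. Also $\delta_n(1-t)\le N^{-2/3}$ and $\delta_n\Theta=O_\PP(t^{1/2}N^{-1/6})=o_\PP(t)$. Therefore
\begin{equation}\label{eq:form}
\delta_n(1-P)\le N^{-2/3}+\delta_n\Theta K'.
\end{equation}
Since $\pm(K-K')\le D_1\delta_n(1-P)$, it follows that $\pm(K-K')\le QK'$ with $Q=D_1(N^{-2/3}K'^{-1}+\delta_n\Theta)$. The matrix $Q$ commutes with $K'$, and $0\le Q\le\frac14+o_\PP(1)$. We may thus assume $Q\le\frac12$. Then
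\[
K\ge K'/2,\qquad\pm(K^{-1}-K'^{-1})\le2QK'^{-1},
\]
and \eqref{eq:haar} gives
\begin{equation}\label{eq:PK}
N^{-1}\Tr PK^{-1}=t+o_\PP(t^2).
\end{equation}

\subsection{Step 2: Removing the extreme eigenvectors of the minor}
Fix $r$, and let $\mathcal J=\{j\in[n]:j\le r\text{ or }j>n-r\}$. Let $W$ and $Y$ be the matrices with columns $\bv_j$ and $\bm y_j=PH\bv_j$, $j\in\mathcal J$. A hat denotes compression to the orthogonal complement of the range of $W$, and inverses of compressions are extended by zero. The $\bm y_j$ are independent Gaussian vectors with covariance $P/N$, and they are independent of $(\mu,\wh H)$. By the Schur formula,
\begin{equation}\label{eq:schur2}
K^{-1}=\wh K^{-1}+(W+\wh K^{-1}Y)S^{-1}(W+\wh K^{-1}Y)^*,\qquad S=\operatorname{diag}(E-\mu_j)_{j\in\mathcal J}-Y^*\wh K^{-1}Y .
\end{equation}
In particular $0\le\wh K^{-1}\le K^{-1}\le2K'^{-1}$, and $K^{-1}-\wh K^{-1}$ has rank at most $2r$. By \eqref{eq:PKP},
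\begin{gather*}
\Tr P(K^{-1}-\wh K^{-1})\le2r\|PK^{-1}P\|=O_\PP(tN^{2/3}),\qquad\|P\wh K^{-1}P\|_\HS=O_\PP(tN^{2/3}),\\
\Tr P\wh K^{-2}\le\|P\wh K^{-1}P\|_\HS\|\wh K^{-1}\|_\HS=O_\PP(tN^{4/3}).
\end{gather*}
We compute the conditional mean and variance of the quadratic forms in $Y$, given $(\mu,\wh H)$. With \eqref{eq:PK} this yields
\begin{equation}\label{eq:Y}
Y^*\wh K^{-1}Y=t+o_\PP(t^2),\qquad\|\wh K^{-1}Y\|^2=O_\PP(tN^{1/3}).
\end{equation}
For $j\le r$ we have $E-\mu_j=2-2q+O_\PP(\delta_n)$, and $\delta_n\ll t^2$. Moreover $2-2q-t=(1-q)^2\sim t^2$. Hence
\begin{equation}\label{eq:S}
S=S_0+o_\PP(t^2),
\end{equation}
where $S_0$ is diagonal, $S_0\ge(1-q)^2$, and $(S_0)_{jj}=(1-q)^2$ for $j\le r$.

Now \eqref{eq:schur2}--\eqref{eq:S} give $N^{-2/3}\|K^{-1}-\wh K^{-1}\|=O_\PP(t^{-1}N^{-1/3})=o_\PP(1)$. The top eigenvalues of $N^{-2/3}K^{-1}$ are $(L-x_i)^{-1}$, and their gaps have tight inverses. Let $\wh\lambda_i=2+N^{-2/3}\wh x_i$ and $\wh\bw_i$ be the eigenvalues and eigenvectors of $\wh H$. By the Weyl and Davis--Kahan inequalities, for fixed $i$ and a suitable phase of $\bw_i$,
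\begin{equation}\label{eq:hat}
x_i-\wh x_i=o_\PP(1),\qquad\|\bw_i-\wh\bw_i\|=o_\PP(1).
\end{equation}

\subsection{Step 3: Independence and Gaussianity}
Step 2 also applies to $H'$, so $x_i'-\wh x_i'=o_\PP(1)$. The difference $\wh K-\wh K'$ involves only $\mu_j-\mu_j'$ with $j\notin\mathcal J$. Compressing \eqref{eq:form} gives
\[
\pm(\wh K-\wh K')\le D_{r+1}\big(N^{-2/3}+\delta_n\Theta\wh K'\big).
\]
By the min-max principle and \eqref{eq:hat}, $|x_i-x_i'|\le D_{r+1}+o_\PP(1)$. Since $r$ is arbitrary, $x_i-x_i'\to0$ in probability. As $H'$ is independent of $\mu$, the eigenvalues of the two levels converge to independent Airy$_\beta$ processes.

For the overlaps, multiply \eqref{eq:schur2} by $(E-\lambda_i)\bw_i^*$ from the left and by $WS$ from the right. Using \eqref{eq:Y} and \eqref{eq:hat}, we find
\[
\bw_i^*W\big(S-(E-\lambda_i)\big)=(E-\lambda_i)\bw_i^*\wh K^{-1}Y=\wh\bw_i^*Y+o_\PP(\sqrt{t/N}),
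\]
and $\wh\bw_i^*Y=O_\PP(\sqrt{t/N})$. Since $E-\lambda_i=o_\PP(t^2)$, \eqref{eq:S} and \eqref{eq:sigma} yield
\[
\sigma^{-1}O_{ij}=\sqrt{N/t}\,\langle\wh\bw_i,\bm y_j\rangle+o_\PP(1),\qquad i,j\le r.
\]
Given $(\mu,\wh H)$, the main terms are jointly Gaussian and independent for different $j$. For equal $j$ their covariances are $t^{-1}\langle\wh\bw_i,P\wh\bw_l\rangle$. As $K'\le2K$,
\[
|\langle\wh\bw_i,(P-t)\wh\bw_l\rangle|\le2\Theta\,(E-\wh\lambda_i)^{1/2}(E-\wh\lambda_l)^{1/2}=o_\PP(t).
\]
So their conditional law converges in probability to that of $(Z_{ij})_{i,j\le r}$. By \eqref{eq:hat}, the $x_i$ are functions of $\wh H$ up to $o_\PP(1)$. This gives the joint convergence.\qed

\section{Critical regime: Proof of Theorem \ref{thm:crit}}\label{sec:crit}

\subsection{Preliminaries: One step near the edge}
The following setting is also used in Section \ref{sec:sub}. Let $i\le N^{1-\varepsilon}$, $\rho=\rho_i$, $\Delta=\Delta_i$ and $k\rho^2\lesssim1$, and fix $L\ge1$. We use \eqref{eq:step} with $\mathfrak m=-1$ and
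\begin{equation}\label{eq:R}
z_\ell=\gamma_i-\frac{N-\ell}N+\ii L\Delta,\qquad R_\ell=\Delta G_\ell,\qquad\wt R_\ell=\Delta\wt G_\ell,\qquad n\le\ell\le N .
\end{equation}
It becomes
\begin{equation}\label{eq:stepR}
\begin{gathered}
R_{\ell+1}-R_\ell=-\rho\wt R_\ell(\bxi\bxi^*-1)\wt R_\ell+N^{-1/2}(\be\bxi^*\wt R_\ell+\wt R_\ell\bxi\be^*)+\mathcal E_\ell,\\
\mathcal E_\ell=\Delta(g_\ell+1)(\be-\wt G_\ell\bh)(\be-\wt G_\ell^*\bh)^*-\Delta\be\be^*-\rho^2R_\ell\wt R_\ell^2 .
\end{gathered}
\end{equation}
If $i$ is fixed, we write $X=O_*(Y)$ when $\|X\|_p\le C_pY$ for all $p$. If $i$ depends on $N$, the same notation allows an additional factor $N^\delta$, for every $\delta>0$.

\begin{lemma}\label{lem:R}
Uniformly in $\ell$,
\[
\|R_\ell\|_\HS=O_*(1),\quad g_\ell+1=O_*(\rho),\quad\|\mathcal E_\ell\|_\HS=O_*(\rho^2),\quad\max_\ell\|R_\ell-R_n\|_\HS=O_*(\sqrt k\rho).
\]
For fixed $i$ and large $N$ we have $\|g_\ell+1\|_2\le C\sqrt L\rho$, with $C$ independent of $L$.
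\end{lemma}

\begin{proof}
We have $\Delta\le\rho^2$ and $t\lesssim\rho$, hence $|z_\ell\sqrt{N/\ell}-2|\lesssim\rho^2$. So \eqref{eq:ll} gives $|g_\ell+1|\prec\rho$ and $\|R_\ell\|_\HS^2\le\Delta\Im\Tr G_\ell\prec1$. Both quantities are deterministically bounded by a power of $N$, which proves the first two bounds for general $i$.

For fixed $i$, apply \eqref{eq:noloss} at level $\ell$. It bounds all moments of $\|R_\ell\|_\HS$ and $\|\wt R_\ell\|_\HS$ uniformly in $L$. Together with \eqref{eq:schur} and \eqref{eq:lde}, it gives $\|1+1/g_\ell\|_p\le C_p\sqrt L\rho$. Since $|g_\ell|\le2$ w.v.h.p., the same bound holds for $g_\ell+1$.

Next, $\|\mathcal E_\ell\|_\HS\le|g_\ell+1|(\Delta+\rho\|\wt R_\ell\bxi\|^2)+\Delta+\rho^2\|R_\ell\|_\HS=O_*(\rho^2)$. The other two terms in \eqref{eq:stepR} are martingale differences with Hilbert--Schmidt norms $O_*(\rho)$ and $O_*(N^{-1/2})$. The last bound follows from the Burkholder--Davis--Gundy inequality in Hilbert space and $k\rho^2\lesssim\sqrt k\rho$.
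\end{proof}

In the rest of this section $k/N^{2/3}\to\alpha$, and \eqref{eq:R} is used with $\gamma_1$ and $\rho=N^{-1/3}$.

\subsection{Step 1: Reduction to a product of Gaussian steps}
Here $\sigma^2\to16/\alpha^3$, so by Proposition \ref{prop:rows} we may replace $H$ with $H(\mu)$. By Proposition \ref{prop:couple} we can couple $\mu$ to a Gaussian spectrum $\mu'$, independently of the Gaussian rows, so that $\|H(\mu)-H(\mu')\|=o_\PP(N^{-2/3})$. By the Weyl and Davis--Kahan inequalities, this replacement changes each variable in part (b) by $o_\PP(1)$. We may therefore assume that $H$ is GOE or GUE.

We identify $s\in[0,\alpha]$ with the level $\ell(s)=n+\lfloor sk/\alpha\rfloor$. By \cite[Theorem 1.5]{GXZ}, together with stationarity and reversibility of the limit,
\begin{equation}\label{eq:GXZ}
\big(x_i^{(\ell(s))}\big)_{i\ge1}\Rightarrow\big(\cA_i(s)\big)_{i\ge1}\qquad\text{in the uniform topology on }[0,\alpha].
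\end{equation}

We choose the phases of the eigenvectors inductively in $\ell\ge n$. Write $\xi_l=\langle\bw_l^{(\ell)},\bxi_\ell\rangle=|\xi_l|\omega_l$ for $l\le\ell$, and let $\omega_{\ell+1}$ be an additional independent uniform phase (a sign if $\beta=1$). The eigenvalue equation gives
\[
\bw_i^{(\ell+1)}=u_i\big(\be+(\lambda_i^{(\ell+1)}-H^{(\ell)})^{-1}\bh\big),
\]
and we take $u_i=|u_i|\overline{\omega_i}$. Then the overlap matrix is $O=C^{(N-1)}\cdots C^{(n)}$, where
\begin{equation}\label{eq:C}
C^{(\ell)}_{il}:=\langle\bw_i^{(\ell+1)},\bw_l^{(\ell)}\rangle=\omega_i\overline{\omega_l}\,c^{(\ell)}_{il},\qquad c^{(\ell)}_{il}=\frac{|u_i||\xi_l|}{\sqrt N(\lambda_i^{(\ell+1)}-\lambda_l^{(\ell)})}.
\end{equation}
The variables $\xi_l$, over all steps, are independent standard Gaussians. Let $\mathcal G$ be generated by $H^{(n)}$, the diagonal entries and all moduli $|\xi_l|$. By the second formula in \eqref{eq:schur} and induction, all eigenvalues and all $c_{il}^{(\ell)}$ are $\mathcal G$-measurable. The phases $\omega$ of all steps are independent, uniform and independent of $\mathcal G$.

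Let $O^{[r]}(s)$ be the ordered product of the upper-left $r\times r$ corners of $C^{(\ell)}$ over $n\le\ell<\ell(s)$, extended by zeros.

\subsection{Step 2: Convergence of the truncated products}
We show that
\begin{equation}\label{eq:trunc}
O^{[r]}\Rightarrow U^{[r]}\quad\text{as processes on $[0,\alpha]$, jointly in $r$ and with \eqref{eq:GXZ}.}
\end{equation}
Let $\Omega_\delta\in\mathcal G$ be the event that $|x_i^{(\ell)}|\le1/\delta$ and $x_i^{(\ell)}-x_{i+1}^{(\ell)}\ge\delta$ for all $i\le r$ and $n\le\ell\le N$. By \eqref{eq:GXZ} and Lemma \ref{lem:nocoll}, $\liminf_N\PP(\Omega_\delta)\to1$ as $\delta\to0$. We work on $\Omega_\delta$.

We first expand a single step, as in \cite{Hua,BCEHK,BDA}. For $i\le r$, the equation for the eigenvalues $\lambda$ of $H^{(\ell+1)}$ can be written as
\[
\frac{|\xi_i|^2}{N(\lambda-\lambda_i^{(\ell)})}=\lambda-h-\frac1N\sum_{l\ne i}\frac{|\xi_l|^2}{\lambda-\lambda_l^{(\ell)}} .
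\]
For $|\lambda-\lambda_i^{(\ell)}|\le\delta N^{-2/3}/2$, the right side differs from $-1/g_\ell$ (with $L=1$) by $O_\prec(N^{-1/3})$, because $\xi_l\prec1$ and $\|\wt R_\ell\|_\HS\prec1$. By Lemma \ref{lem:R} it equals $1+O_\prec(N^{-1/3})$. So there is a root just above $\lambda_i^{(\ell)}$, and by interlacing
\[
N(\lambda_i^{(\ell+1)}-\lambda_i^{(\ell)})=|\xi_i|^2\big(1+O_\prec(N^{-1/3})\big).
\]
We insert this into \eqref{eq:C} and drop the superscript $(\ell)$. For all $l\ne i$,
\[
\frac{c_{il}}{c_{ii}}=N^{-1/3}\frac{|\xi_i\xi_l|}{x_i-x_l}\big(1+O_\prec(N^{-1/3})\big),\qquad\frac{|u_i|}{c_{ii}}\prec N^{-1/2}.
\]
The normalization $|u_i|^2+\sum_lc_{il}^2=1$ now gives
\begin{equation}\label{eq:Cexp}
C_{il}=\frac{N^{-1/3}\xi_i\overline{\xi_l}}{x_i-x_l}+\omega_i\overline{\omega_l}\,O_\prec(N^{-2/3}),\qquad
C_{ii}=1-\frac{N^{-2/3}}2\sum_{l\ne i}\frac{|\xi_i\xi_l|^2}{(x_i-x_l)^2}+O_\prec(N^{-1}),
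\end{equation}
where the $O_\prec$ terms are $\mathcal G$-measurable.

Given $\mathcal G$, the processes $B^N_{il}(s)=N^{-1/3}\sum_{n\le\ell<\ell(s)}\xi_i\overline{\xi_l}$, $i<l$, have independent centered increments of size $O_\prec(N^{-1/3})$. Different pairs $(i,l)$ are uncorrelated, and for $\beta=2$ the real and imaginary parts are uncorrelated with equal variances. The conditional variances $N^{-2/3}\sum|\xi_i\xi_l|^2$ converge to $s$ by the law of large numbers. By the functional central limit theorem, applied conditionally on $\mathcal G$, we get $B^N\Rightarrow B$ jointly with \eqref{eq:GXZ}, with $B$ independent of $\cA$.

Let $Z^N(s)$ be the $r\times r$ corner of $\sum_{n\le\ell<\ell(s)}(C^{(\ell)}-1)$, so that $\dif O^{[r]}(s)=\dif Z^N(s)\,O^{[r]}(s-)$. Given $\mathcal G$, the off-diagonal entries of $Z^N$ are martingales with tight quadratic variation and vanishing jumps. The errors in \eqref{eq:Cexp} contribute a martingale with quadratic variation $O_\prec(N^{-2/3})$.

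The diagonal entries of $Z^N$ are monotone. On $\Omega_\delta$ we have $(x_i-x_l)^{-2}\le C_\delta(1+x_l^2)^{-1}$. So by \eqref{eq:noloss} the terms with $l>M$ contribute $O(M^{-1/3})$ in expectation. Each remaining term converges by the law of large numbers and \eqref{eq:GXZ}. Hence, jointly,
\[
Z^N_{il}\Rightarrow\int_0^\cdot\frac{\dif B_{il}}{\cA_i-\cA_l},\qquad Z^N_{ii}\Rightarrow-\frac12\int_0^\cdot V_i(s)\,\dif s .
\]
Here, and to conclude \eqref{eq:trunc}, we use \cite[Theorems 2.2 and 5.4]{KP}. If the driving processes converge and are sums of a martingale with bounded expected quadratic variation and a process with bounded expected total variation, possibly after localization, then stochastic integrals and solutions of linear equations converge jointly with them.

\subsection{Step 3: No escape to high indices}
Fix $j\le r$. Expand $O_{ij}$ as a sum over paths $j=i_n,i_{n+1},\dots,i_N=i$ of the products $\prod_\ell C^{(\ell)}_{i_{\ell+1}i_\ell}$. Two distinct paths give orthogonal terms given $\mathcal G$. Indeed, at the first step where they separate, the phases contribute a factor $\omega_l\overline{\omega_{l'}}$ with $l\ne l'$. Given the matrix, let $J$ be the Markov chain with $J_n=j$ that moves from $l$ to $i$ at step $\ell$ with probability $(c_{il}^{(\ell)})^2$. Let $\pi_r$ be the probability that $J$ leaves $[r]$ by time $N$. By orthogonality, for $r'>r$ and $s\le\alpha$,
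\begin{equation}\label{eq:paths}
\begin{gathered}
\sum_i\E|O_{ij}-O_{ij}^{[r]}(\alpha)|^2=\pi_r,\qquad\sum_i\E|O^{[r']}_{ij}(s)-O_{ij}^{[r]}(s)|^2\le\pi_r,\\
\sum_i\E|O_{ij}^{[r]}(s)|^2\ge1-\pi_r .
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{eq:escape}
\lim_{r\to\infty}\limsup_{N\to\infty}\pi_r=0 .
\end{equation}

Take $L$ large in \eqref{eq:R} and put $y_l^{(\ell)}=N^{2/3}(\lambda_l^{(\ell)}-\Re z_\ell)=(1+o(1))x_l^{(\ell)}+O(1)$. With $\bv=\bw^{(\ell)}_{J_\ell}$, define
\[
\varphi_\ell=\frac{L^2}{L^2+(y_{J_\ell}^{(\ell)})^2}=L\Im\langle\bv,R_\ell\bv\rangle .
\]
Averaging $\varphi_{\ell+1}$ over the next jump of $J$ gives $L\Im\langle\bv,R_{\ell+1}\bv\rangle$, by the spectral theorem. The vector $\bxi_\ell$ is independent of $(H^{(\ell)},J_n,\dots,J_\ell)$. So by \eqref{eq:stepR} the drift of $\varphi_\ell$ comes from $\mathcal E_\ell$ alone. Using $\|R_\ell\|,\|\wt R_\ell\|\le1/L$ and Lemma \ref{lem:R}, its $L^1$ norm is at most
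\[
L\,\E|\langle\bv,\mathcal E_\ell\bv\rangle|\le CL\big(\rho\|g_\ell+1\|_2L^{-2}+\rho^2L^{-3}\big)\le CN^{-2/3}L^{-1/2}.
\]
Let $\tau$ be the exit time of $J$ from $[r]$, or $N$ if there is no exit. Since $\E(1-\varphi_n)\le CL^{-2}$, optional stopping gives $\E(1-\varphi_\tau)\le CL^{-1/2}$, with $C$ independent of $r$ and $L$.

Suppose that $J$ exits and $\varphi_\tau>1/2$. Then $y_r^{(\tau)}>-L$. So either $y_1^{(\tau)}>L$, or $r$ of the points $y_l^{(\tau)}$ lie in $[-L,L]$, in which case $\|R_\tau\|_\HS^2\ge r/(2L^2)$. Therefore
\[
\pi_r\le2CL^{-1/2}+\PP\Big(\max_\ell y_1^{(\ell)}>L\Big)+\frac{2L^2}r\,\E\max_\ell\|R_\ell\|_\HS^2 .
\]
Let $N\to\infty$, then $r\to\infty$, then $L\to\infty$. By Lemma \ref{lem:R} and \eqref{eq:GXZ} we obtain \eqref{eq:escape}.

The matrices $O^{[r]}$ are contractions. By \eqref{eq:trunc}, so are the $U^{[r]}$, and the last two bounds in \eqref{eq:paths} pass to the limit. Thus the $j$-th column of $U^{[r]}(s)$ is Cauchy in $L^2(\PP;\ell^2)$, uniformly in $s\le\alpha$, and its limit has norm one. This proves (a). Part (b) follows from \eqref{eq:trunc}, the first identity in \eqref{eq:paths}, and \eqref{eq:escape}.

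\subsection{Step 4: Support and mean}
For $p>i$ let $\mathcal S_p$ be the support of the law of $\bm u=(U_{lj}(\alpha))_{l\le p}$. Let $M=-M^*$ be a $p\times p$ matrix with zero diagonal, real if $\beta=1$. On $[\alpha-\delta,\alpha]$, add the drift $\delta^{-1}M_{ll'}(\cA_l-\cA_{l'})\,\dif s$ to $\dif B_{ll'}$ for $l,l'\le p$. By the Cameron--Martin theorem, applied given $\cA$, the shifted noise has an equivalent law. Hence the corresponding vector $\bm u^\delta$ is well defined and lies in $\mathcal S_p$ almost surely.

In the first $p$ equations of \eqref{eq:flow}, the shift adds the linear drift with matrix $\delta^{-1}M$. On $[\alpha-\delta,\alpha]$, the other terms have quadratic variation and total drift at most $\sum_{l\le p}\int_{\alpha-\delta}^\alpha V_l\,\dif s$, uniformly in $r$. By Duhamel's formula, $\bm u^\delta\to\ee^M\bm u$ in probability as $\delta\to0$. Thus $\ee^M\mathcal S_p\subset\mathcal S_p$.

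Write $\bm z\in\mathcal S_p$ as a real linear combination of unit vectors $\bm f\parallel\be_i$ and $\bm f'\perp\be_i$. The matrices $M=\vartheta(\bm f'\bm f^*-\bm f\bm f'^*)$, $\vartheta\in\R$, have zero diagonal, and $|(\ee^M\bm z)_i|$ takes every value in $[0,\|\bm z\|]$. By (a), $\|\bm z\|$ can be taken arbitrarily close to one for large $p$. So the support of $|U_{ij}(\alpha)|^2$ is $[0,1]$.

For the mean, let $x_i(s)$ and $\bw_i(s)$ be the rescaled eigenvalues and the eigenvectors of the Ornstein--Uhlenbeck process $H_{sN^{-1/3}}$. Let $p_{ij}(s)$ be the conditional expectation of $|\langle\bw_i(s),\bw_j(0)\rangle|^2$ given the eigenvalue paths. The gradient of $\lambda_i$ is $\bw_i\bw_i^*$. So for $f\in C_c^\infty(\R)$, Gaussian integration by parts gives
\begin{equation}\label{eq:cov}
\E\big[\big(f(x_i(0))-f(x_i(\alpha))\big)f(x_j(0))\big]=\frac1\beta\int_0^\alpha\ee^{-sN^{-1/3}/2}\,\E\big[f'(x_i(s))f'(x_j(0))p_{ij}(s)\big]\dif s .
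\end{equation}
By the Dyson eigenvector flow \cite{BY}, $p_{ij}(s)$ is the transition probability from $j$ to $i$ of the chain with jump rates $(x_l(s)-x_{l'}(s))^{-2}$. Let $p_{ij}^{[r]}$ be the same quantity for the chain killed on leaving $[r]$. Then $0\le p_{ij}-p_{ij}^{[r]}\le1-\sum_lp_{lj}^{[r]}$.

The function $p^{[r]}$ solves a linear system of $r$ differential equations. Its coefficients converge in law in $L^1[0,\alpha]$, by Lemma \ref{lem:nocoll} and \eqref{eq:noloss}. By It\^o's formula, the limiting system is the one solved by $\E[|U_{ij}^{[r]}(s)|^2\mid\cA]$. In \eqref{eq:cov} we now let $N\to\infty$, then $r\to\infty$ using Step 3, and finally $f(x)\to x$ with $|f(x)|\le|x|$ and $f'\to1$ boundedly. This gives
\[
\E\cA_i(0)\cA_j(0)-\E\cA_i(\alpha)\cA_j(0)=\frac1\beta\int_0^\alpha\E|U_{ij}(s)|^2\,\dif s .
\]
The integrand is a locally uniform limit of continuous functions, and \eqref{eq:mean} follows.\qed

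\section{Green function comparison: Proof of Propositions \ref{prop:rows} and \ref{prop:couple}}\label{sec:GFT}

In this section we also allow $n=0$, in which case $H^\circ$ is GOE/GUE. Fix a small $\varepsilon>0$ and consider the observables
\begin{equation}\label{eq:T}
T=\frac{\Im\langle\bv,G(z)\bv\rangle}{N^{2/3}\varsigma^2},\qquad z=\pm2+N^{-2/3}\zeta,\quad\Im\zeta\ge N^{-\varepsilon},\quad|\zeta|\le N^\varepsilon .
\end{equation}
Here $(\bv,\varsigma)$ is either $(\be_a,N^{-1/2})$, with $\be_a$ a coordinate vector, or $(\bw_j^{(n)},\sigma)$.

\begin{lemma}\label{lem:GFT}
Let $\cX=(\cX_1,\dots,\cX_d)$ with $d\le N^\varepsilon$, where each $\cX_s$ is an integral of observables \eqref{eq:T} against a deterministic signed measure of total variation at most $N^\varepsilon$. Let $F:\R^d\to\R$ and its partial derivatives up to order five be bounded by a constant; $F$ may depend on $H^{(n)}$. Then, for an absolute constant $C$ and large $N$,
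\[
|\E F(\cX(H))-\E F(\cX(H^\circ))|\le N^{-1/6+C\varepsilon}.
\]
\end{lemma}

\begin{proof}
In this proof $\prec$ also hides factors $N^{C\varepsilon}$. We interpolate the entries outside $H^{(n)}$ by $h_{ab}\cos\vartheta+h_{ab}^\circ\sin\vartheta$, $0\le\vartheta\le\pi/2$. This gives Wigner matrices with the same minor. For each of them $\max_i|\langle\bw_i,\bv\rangle|\prec\varsigma$, by \eqref{eq:rig} or by Theorem \ref{thm:bound}. Rigidity gives $\sum_i|\lambda_i-z|^{-1}\prec N$ and $\sum_i|\lambda_i-z|^{-2}\prec N^{4/3}$.

Let $\bm f$ stand for $G\bv/(\varsigma\sqrt N)$ or $G^*\bv/(\varsigma\sqrt N)$, and put $\bm g=N^{1/3}(\Im G)\bv/(\varsigma\sqrt N)$. The spectral decomposition, \eqref{eq:ll} and \eqref{eq:rig} give, for deterministic unit vectors $\bm x$,
\begin{equation}\label{eq:fg}
\begin{gathered}
|\langle\bm x,\bm f\rangle|+|\langle\bm x,\bm g\rangle|+N^{1/3}|(\Im G)_{ab}|\prec1,\\
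\frac1N\sum_a|f_a|^2\prec N^{-2/3},\qquad|G_{ab}-m\delta_{ab}|\prec N^{-1/3}.
\end{gathered}
\end{equation}
Let $\partial^p$ be any derivative of order $p\ge1$ in $h_{ab}$ and $h_{ba}$. Then $\partial^p\Im G$ is a sum of terms
\[
\pm\frac1{2\ii}\big(GA_1G\cdots A_pG-G^*A_1G^*\cdots A_pG^*\big),\qquad A_s\in\{\be_a\be_b^*,\be_b\be_a^*\}.
\]
By telescoping, each of these is a sum of $p+1$ products containing exactly one factor $\Im G$. So each term of $\partial^pT$ is a product of two entries of $\bm f$ or $\bm g$, possibly conjugated, and $p-1$ entries of $G$, $G^*$ or $N^{1/3}\Im G$. Call the entries of $\bm f$, $G$ and $G^*$ \emph{plain}. Each term has exactly $p$ plain factors, and at least one of them is an entry of $\bm f$. By the chain rule, the last statement also holds for $\partial^pF(\cX)$, up to a bounded derivative of $F$.

All factors are $O_\prec(1)$. This remains true if $h_{ab}$ is changed by $O(N^{-1/2+\varepsilon})$. Indeed, $G$ then changes by $\sum_{x,y\in\{a,b\}}\kappa_{xy}G\be_x\be_y^*G$ with $\kappa_{xy}=O(N^{-1/2+\varepsilon})\ll N^{-1/3}$.

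The second moments of the off-diagonal entries match. The cumulant expansion (see e.g.\ \cite{HKR}) therefore shows that $\frac{\dif}{\dif\vartheta}\E F(\cX)$ is, up to $O(N^{-1/2+C\varepsilon})$, a sum of boundedly many terms
\[
N^{-1}\sum_ac_{aa}\E\,\partial^2F,\qquad N^{-3/2}\sum_{a\ne b}c_{ab}\E\,\partial^3F,\qquad N^{-2}\sum_{a\ne b}c_{ab}\E\,\partial^4F ,
\]
with bounded deterministic coefficients $c_{ab}$. The first and the last are $O(N^{-1/3+C\varepsilon})$ by \eqref{eq:fg}, because they contain an entry of $\bm f$.

A third order term has three plain factors. Split each plain matrix entry into $m\delta_{xy}$ or $\overline m\delta_{xy}$ and an error $O_\prec(N^{-1/3})$. If at least two of the three factors are errors or entries of $\bm f$, then the Cauchy--Schwarz inequality bounds the sum over $a,b$ by $O_\prec(N^{4/3})$.

Otherwise there is a single entry of $\bm f$, so all three derivatives act on the same $T$, and both matrix entries are replaced by Kronecker deltas. Each of $a,b$ occurs three times as an index. So, up to conjugation, exchange of $a$ and $b$, and a bounded factor independent of $a,b$, the sum is
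\[
\sum_a\overline{f_a}\sum_bc_{ab}g_b\prec\sqrt N\sum_a|f_a|\prec N^{7/6},
\]
by the first line of \eqref{eq:fg}. In both cases the contribution is $O(N^{-1/6+C\varepsilon})$.
\end{proof}

Averaging \eqref{eq:T} over $\bv=\be_a$ at the upper edge gives $\sum_i\Im(x_i-\zeta)^{-1}$. The choice $\bv=\bw_j^{(n)}$ gives $\sum_i\sigma^{-2}|O_{ij}|^2\Im(x_i-\zeta)^{-1}$.

\begin{proof}[Proof of Proposition \ref{prop:couple}]
Take $n=0$, a small $\kappa>0$ and $\varepsilon=3\kappa$. For integers $|s|\le N^{2\kappa}$ put $u_s=sN^{-\kappa}$ and
\[
\cX_s=\frac1\pi\int_{u_s}^{2N^\kappa}\sum_i\Im\frac1{x_i-u-\ii N^{-3\kappa}}\,\dif u,\qquad\cN(u)=\#\{i:x_i\ge u\}.
\]
W.v.h.p., $x_1\le N^\kappa$ and $\cN(-2N^\kappa)\lesssim N^{3\kappa/2}$. A point $x_i\ge u_{s+1}$ contributes $1-O(N^{-2\kappa})$ to $\cX_s$. A point $x_i<u_{s-1}$ contributes $O(N^{-2\kappa})$, and only $O(N^{-2\kappa}x_i^{-2})$ if $x_i<-2N^\kappa$. Hence, w.v.h.p.,
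\begin{equation}\label{eq:sandwich}
\cN(u_{s+1})-\tfrac18\le\cX_s\le\cN(u_{s-1})+\tfrac18 .
\end{equation}
Let $\cX$ collect these variables and their analogues at the lower edge, and let $\cX'$ be the same vector for GOE/GUE.

For a Borel set $\mathcal B$, let $\mathcal B^\delta$ be its $\delta$-neighbourhood in the maximum norm. Convolve the indicator of $\mathcal B^{1/8}$ with a product mollifier supported in $[-\frac18,\frac18]^d$. The partial derivatives of the result up to order five are bounded independently of $d$ and $\mathcal B$. For small $\kappa$, Lemma \ref{lem:GFT} gives $\PP(\cX\in\mathcal B)\le\PP(\cX'\in\mathcal B^{1/4})+N^{-1/7}$. By Strassen's theorem there is a coupling with $\PP(\|\cX-\cX'\|_\infty>1/4)\le N^{-1/7}$, and we extend it to the matrices.

Counting functions are integers. So on the good event \eqref{eq:sandwich} gives $\cN(u_{s+1})\le\cN'(u_{s-1})$, and the same with the two matrices exchanged. Together with the lower edge this yields $N^{2/3}|\lambda_j-\lambda_j'|\le3N^{-\kappa}$ for $\hat\jmath\le N^\kappa$. For the other indices, rigidity gives $N^{2/3}|\lambda_j-\lambda_j'|\prec N^{-\kappa/3}$. This proves the first statement with $c=\kappa/4$.

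For GOE/GUE and $p\ge20$, Lemma \ref{lem:gauss} gives $\|\mathcal D_r\|_p^p\le C_p\sum_{j\ge r}j^{-p/4}\le C_p'r^{-p/5}$. The general case follows from the coupling. Its exceptional event contributes $o(1)$, because $\mathcal D_1\prec1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rows}]
Consider the random measures $\nu_0=\sum_i\delta_{x_i}$ and $\nu_j=\sum_i\sigma^{-2}|O_{ij}|^2\delta_{x_i}$, $j\ge1$. A function $f\in C_c^\infty(\R)$ differs from its Poisson extension at height $y\le1$ by $O(y/(1+x^2))$. By rigidity and Theorem \ref{thm:bound},
\[
\int f\,\dif\nu_j=\frac1\pi\int f(u)\int\Im\frac{\nu_j(\dif x)}{x-u-\ii N^{-\varepsilon/2}}\,\dif u+O_\prec(N^{-\varepsilon/2}).
\]
Lemma \ref{lem:GFT} applies to finitely many of these integrals, jointly with finitely many $x_j^{(n)}$. So $(\nu_j)_{j\ge0}$ and $(x_j^{(n)})_{j\ge1}$ have the same joint limit law for $H$ and $H^\circ$, where measures carry the vague topology. The limit of $\nu_0$ is a simple point process, $x_1$ is tight, and each $\nu_j$ is carried by the atoms of $\nu_0$. Hence the positions and the weights of the top atoms converge as well.
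\end{proof}

\section{Subcritical regime: Proof of Theorems \ref{thm:sub} and \ref{thm:interm}}\label{sec:sub}

We treat both theorems together, using \eqref{eq:R} with $L=1$. Put $\kappa=k\rho^2\to0$. For fixed $i$ let $\Lambda=\kappa^{-1/40}\wedge\log N$. In the setting of Theorem \ref{thm:interm} let $\Lambda=N^\delta$, with $\delta>0$ arbitrarily small. In both cases $\Lambda^{20}\le\kappa^{-1/2}\wedge N^{1/6}$ for large $N$, and a variable that is $O_*(1)$ is at most $\Lambda$ with probability tending to one.

\subsection{Step 1: Expansion of the resolvent}
We have $\wt R_\ell-R_\ell=\rho R_\ell\wt R_\ell$ and $\rho\le\sqrt\kappa$. So Lemma \ref{lem:R} gives $\|\wt R_\ell-R_n\|_\HS=O_*(\sqrt\kappa)$. Sum \eqref{eq:stepR} over $\ell$ and replace $\wt R_\ell$ with $R_n$ in the first term. The replacement error is a martingale with increments $O_*(\rho\sqrt\kappa)$ in Hilbert--Schmidt norm, so it is $O_*(\kappa)$. The second term sums to $O_*(\sqrt{k/N})$, and $\sqrt{k/N}\le\sqrt\kappa N^{-1/6}$. The third sums to $O_*(\kappa)$. Hence, with probability tending to one,
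\begin{equation}\label{eq:expand}
\max_\ell\|R_\ell-R_n\|_\HS\le\Lambda\sqrt\kappa,\qquad\|R_N-R_n+\sqrt\kappa R_n\Xi R_n\|_\HS\le2\Lambda^{-19}\sqrt\kappa .
\end{equation}
Here $\Xi$ is the compression of $k^{-1/2}\sum_{n\le\ell<N}(\bxi_\ell\bxi_\ell^*-1)$ to level $n$. We write $\Xi_{ll'}=\langle\bw_l^{(n)},\Xi\bw_{l'}^{(n)}\rangle$.

The nonzero eigenvalues of $R_n$ are $1/y_l$, where $y_l=(\lambda_l^{(n)}-z_n)/\Delta$. We have $\gamma_i^{(n)}-\gamma_i^{(N)}+t=O(t^2+t\rho^2)=O(\Delta)$. By tightness for fixed $i$, and by rigidity and \eqref{eq:gap} in general,
\begin{equation}\label{eq:good}
|y_i|\le\Lambda,\qquad\min_{l\ne i}|y_i-y_l|\ge1/\Lambda
\end{equation}
with probability tending to one. We assume \eqref{eq:expand} and \eqref{eq:good} from now on. Then $1/y_i$ has distance at least $1/(2\Lambda^3)$ from the rest of the spectrum of $R_n$, including zero.

\subsection{Step 2: The index is preserved}
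The matrices $R_\ell$ are normal. By the Hoffman--Wielandt inequality, their spectra can be matched with that of $R_n$ to within $\Lambda\sqrt\kappa$. Put
\[
E_\ell=\lambda_i^{(n)}+\frac{\ell-n}N+\frac\Delta{2\Lambda}.
\]
It follows that $H^{(\ell)}$ has no eigenvalue within $\Delta/(4\Lambda)$ of $E_\ell$. Moreover, its largest eigenvalue below $E_\ell$ is the one matched to $1/y_i$. We claim that this eigenvalue has index $i$ for every $\ell$.

This is clear for $\ell=n$. Since $1/N=\rho\Delta\ll\Delta/\Lambda$, the matrix $H^{(\ell)}$ has equally many eigenvalues above $E_\ell$ and above $E_{\ell+1}$. By the additivity of inertia under Schur complements, $H^{(\ell+1)}$ and $H^{(\ell)}$ have equally many eigenvalues above $E_{\ell+1}$ provided that
\[
g^0:=\langle\be,(H^{(\ell+1)}-E_{\ell+1})^{-1}\be\rangle<0 .
\]
We have $|E_{\ell+1}-z_{\ell+1}|\le2\Lambda\Delta$, and $|\lambda-z_{\ell+1}|\lesssim\Lambda^2|\lambda-E_{\ell+1}|$ on the spectrum of $H^{(\ell+1)}$. The resolvent identity gives $|g^0-g_\ell|\lesssim\Lambda^3\Im g_\ell$. Hence $g^0=-1+O_\prec(\Lambda^3\rho)$, which is negative for all $\ell$ w.v.h.p. This proves the claim.

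\subsection{Step 3: Perturbation theory and central limit theorem}
We apply first order perturbation theory to the isolated eigenvalue $1/y_i$ of $R_n$. By \eqref{eq:expand}, the second order errors for the eigenvalue and the eigenvector are $O(\Lambda^8\kappa)=O(\Lambda^{-12}\sqrt\kappa)$. By Step 2, and with a suitable phase,
\begin{gather*}
\frac\Delta{\lambda_i^{(N)}-z_N}=\frac1{y_i}-\sqrt\kappa\,\frac{\Xi_{ii}}{y_i^2}+O(\Lambda^{-12}\sqrt\kappa),\\
\Big\|\bw_i^{(N)}-\bw_i^{(n)}-\sqrt\kappa\sum_{l\ne i}\frac{\Xi_{li}}{y_i-y_l}\bw_l^{(n)}\Big\|=O(\Lambda^{-12}\sqrt\kappa).
\end{gather*}
Since $z_N-z_n=k/N$ and $\sqrt\kappa\Delta=\sqrt k/N$, we obtain
\begin{equation}\label{eq:subfinal}
\frac{N(\lambda_i^{(N)}-\lambda_i^{(n)})-k}{\sqrt k}=\Xi_{ii}+o_\PP(1),\qquad
\sqrt{\frac{1-|O_{ii}|^2}\kappa}=\bigg(\sum_{l\ne i}\frac{|\Xi_{li}|^2}{(y_i-y_l)^2}\bigg)^{1/2}+o_\PP(1).
\end{equation}

Given $H^{(n)}$, any finite family of entries $\Xi_{ll'}$ is a normalized sum of $k$ independent centered vectors with bounded moments. Its covariances differ from those of $\Gamma$ only by fourth cumulant terms, which are $O(\max_l\|\bw_l^{(n)}\|_\infty^2)=O_\prec(1/N)$. If $k\to\infty$, Lyapunov's theorem shows that the family converges to the corresponding entries of $\Gamma$, asymptotically independently of $H^{(n)}$. For every $k$ we have $\E[|\Xi_{li}|^2\mid H^{(n)}]\lesssim1$.

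For fixed $i$, the terms $l>M$ in \eqref{eq:subfinal} therefore contribute $O_\PP(M^{-1/3})$, by \eqref{eq:noloss}. Since $\kappa/(y_i-y_l)^2=(1+o(1))kN^{-2/3}(x_i^{(n)}-x_l^{(n)})^{-2}$, Theorem \ref{thm:sub} follows. For general $i$, rigidity and \eqref{eq:good} give $\sum_{l\ne i}(y_i-y_l)^{-2}\prec\Lambda^2$. As $\delta$ is arbitrary, Theorem \ref{thm:interm} follows.\qed

\section{Intermediate eigenvalues: Proof of Theorem \ref{thm:log}}\label{sec:log}

Fix $0<\varepsilon<a$. Put $\rho=\rho_i$, $\eta=N^\varepsilon\Delta_i\ll\rho^2$, $z=\gamma_i^{(N)}+\ii\eta$ and $z'=\gamma_i^{(n)}+\ii\eta$, and define
\[
\Phi=\Im\Tr\log(z-H^{(N)}),\qquad\Phi'=\Im\Tr\log(z'-H^{(n)}).
\]
We write ``const'' for deterministic quantities.

\subsection{Step 1: Reduction to a mesoscopic statistic}
We use the following single-level result \cite{Gus,OR}, in the form of \cite[Theorem 1.6]{Bou}. If $|j-i|\sim N^\varepsilon$, then $(\chi_i,\chi_j)$ converges to a centered Gaussian vector with unit variances and correlation $1-\varepsilon/a$. By Lemma \ref{lem:gauss}, $\|\chi_j\|_4\lesssim1$ for all $j$. Hence $\E\chi_j\to0$ and $\|\chi_i-\chi_j\|_2^2\to2\varepsilon/a$ whenever $|j-i|\sim N^\varepsilon$.

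Expand $\Phi$ around the classical locations. By rigidity, the second order error is $O_\prec(\sum_j\Delta_j^2|z-\gamma_j|^{-2})=O_\prec(N^{-\varepsilon})$. Thus
\[
\sqrt{\beta/\log i}\;\Phi=\mathrm{const}+\bar\chi+o_\PP(1),\qquad\bar\chi=\sum_jp_j\chi_j,\quad p_j=\frac\eta{N\sin\theta_j\,|z-\gamma_j|^2}.
\]
The weights $p_j$ discretize the Poisson kernel. Their sum tends to one, and all but $O(1/M)+o(1)$ of it comes from $N^\varepsilon/M\le|j-i|\le MN^\varepsilon$. Therefore
\begin{equation}\label{eq:meso}
\|\bar\chi\|_4\lesssim1,\qquad\E\bar\chi\to0,\qquad\limsup_N\|\chi_i-\bar\chi\|_2\le\sqrt{2\varepsilon/a}.
\end{equation}
The same holds at level $n$, with $\Phi'$ and a corresponding variable $\bar\chi'$.

\subsection{Step 2: Martingale central limit theorem}
Let $\mathfrak m=m(z)$ and $\mathfrak m'=q^{-1}m(z'/q)$. Define $z_\ell$ for $\ell\le N$ and $z_\ell'$ for $\ell\le n$ by the first formula in \eqref{eq:char}, so that $z_N=z$ and $z_n'=z'$. We start from $\ell_0=\lfloor N/2\rfloor$. Let $\mathcal L_\ell=\Tr\log(z_\ell-H^{(\ell)})$. The point $z_{\ell_0}$ is at distance $\gtrsim1$ from the spectrum of $H^{(\ell_0)}$, and $\eta_{\ell_0}\lesssim\rho$. So rigidity gives $\Im\mathcal L_{\ell_0}=\mathrm{const}+O_\prec(\rho)$.

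By \eqref{eq:schur}, $-1/g_\ell=-1/\mathfrak m+\zeta_\ell+\delta_\ell$, where, by \eqref{eq:lde} and \eqref{eq:ll},
\[
\zeta_\ell=\bh^*\wt G_\ell\bh-\frac1N\Tr\wt G_\ell-h\prec\Psi_\ell,\qquad\delta_\ell=\frac1N\Tr\wt G_\ell-\frac{\ell+1}N\mathfrak m\prec\frac1{N\eta_\ell}.
\]
Moreover,
\[
\mathcal L_{\ell+1}-\mathcal L_\ell=\log(-1/g_\ell)-\int_{z_\ell}^{z_{\ell+1}}\Tr(H^{(\ell)}-w)^{-1}\dif w .
\]
By \eqref{eq:ll} and Cauchy's estimate, the second term, with its sign, equals $\mathrm{const}+\mathfrak m\delta_\ell+O_\prec((N\eta_\ell)^{-2})$. When we expand the logarithm, the terms linear in $\delta_\ell$ cancel:
\begin{equation}\label{eq:logdet}
\mathcal L_{\ell+1}-\mathcal L_\ell=\mathrm{const}-\mathfrak m\zeta_\ell-\tfrac12\mathfrak m^2\zeta_\ell^2+O_\prec\Big(\frac{\Psi_\ell}{N\eta_\ell}\Big).
\end{equation}
The same holds with primes. Let $\E_\ell$ denote expectation given $H^{(\ell)}$. Gaussianity, the resolvent identity and \eqref{eq:ll}, with Cauchy's estimate for nearby parameters, give
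\begin{equation}\label{eq:qv}
\E_\ell\,\zeta_\ell\zeta_\ell'=\frac2{\beta N}\Big(1+\frac1N\Tr\wt G_\ell\wt G_\ell'\Big)=\frac2{\beta N}\,\frac1{1-\frac\ell N\mathfrak m\mathfrak m'}+O_\prec\Big(\frac1{N^2(\eta_\ell\wedge\eta_\ell')^2}\Big).
\end{equation}
The analogous formula holds for every pair among $\zeta_\ell,\zeta_\ell'$ and their conjugates.

By \eqref{eq:sums}, the errors in \eqref{eq:logdet} and \eqref{eq:qv} sum to $O_\prec(N^{-\varepsilon/2})$, and $\sum_\ell\E|\zeta_\ell|^4\to0$. In particular $\sum_\ell\zeta_\ell^2=\mathrm{const}+o_\PP(1)$. Up to constants and $o_\PP(1)$, the variables $\Phi$ and $\Phi'$ are therefore the martingales
\[
-\sum_{\ell_0\le\ell<N}\Im(\mathfrak m\zeta_\ell)\qquad\text{and}\qquad-\sum_{\ell_0\le\ell<n}\Im(\mathfrak m'\zeta_\ell').
\]
Summing \eqref{eq:qv}, we find that their predictable covariation is
\[
\frac1\beta\log\bigg|\frac{1-q^2\mathfrak m\mathfrak m'}{1-q^2\mathfrak m\overline{\mathfrak m'}}\bigg|+O_\PP(1)=\frac1\beta\log\frac{t+\rho}{t+\eta/\rho}+O_\PP(1).
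\]
Here we used that $-\mathfrak m$ and $-q\mathfrak m'$ lie at distance $\sim\eta/\rho$ inside the unit circle, and that their arguments are negative, of order $\rho$, and differ by $O(t\rho+\eta/\rho)$. In the same way, both predictable variations equal $\beta^{-1}\log(\rho^2/\eta)+O_\PP(1)$.

Now $\rho^2/\eta\sim N^{a-\varepsilon}$ and $\rho/t\sim N^{(2+a)/3-b}$. By the martingale central limit theorem, $(\bar\chi,\bar\chi')$ converges to a Gaussian vector with variances $1-\varepsilon/a$ and covariance
\[
\min\Big\{1-\frac\varepsilon a,\ \Big(\frac{2+a-3b}{3a}\Big)_+\Big\}.
\]
No recentering is needed and the limit is centered, by the first two statements in \eqref{eq:meso}. We let $\varepsilon\to0$ and use the third.\qed

\appendix
\section{Two facts on the Gaussian ensembles}

\begin{lemma}\label{lem:gauss}
For GOE/GUE and all $j,p$, we have $\|\lambda_j-\gamma_j\|_p\le C_p\Delta_j\sqrt{\log(1+\hat\jmath)}$.
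\end{lemma}

\begin{proof}
Let $\cN(E)=\#\{j:\lambda_j\ge E\}$ and $\nu(E)=N\int_E^\infty\rho_{sc}$. For GUE, $\cN(E)$ is distributed as a sum of independent Bernoulli variables. Its mean is $\nu(E)+O(1)$ \cite{GT}, and its variance is $O(\log(2+\nu(E)))$. The variance bound is \cite[Lemma 2.3]{Gus} for $E\ge0$ and large $\nu(E)$. It follows from the bound on the mean for bounded $\nu(E)$, and from symmetry for $E<0$. By Bernstein's inequality,
\begin{equation}\label{eq:count}
\|\cN(E)-\nu(E)\|_p\le C_p\sqrt{\log(2+\nu(E))}.
\end{equation}
The even-numbered points in the union of independent GOE spectra of sizes $N$ and $N+1$, with the same entry variance, form a GUE spectrum \cite{FR}. By interlacing, the sum of two independent copies of the GOE counting function thus equals twice a GUE counting function, up to $O(1)$. By Jensen's inequality, \eqref{eq:count} holds for GOE as well.

By symmetry assume $j\le(N+1)/2$. Apply \eqref{eq:count} and Markov's inequality at the energies with $\nu(E)=j\pm u$, $u>0$. This gives $\|\nu(\lambda_j)-j\|_p\le C_p\sqrt{\log(1+j)}$. Since $\rho_{sc}$ is concave on $[-2,2]$,
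\[
|\lambda_j-\gamma_j|\lesssim\Delta_j\big(1+|\nu(\lambda_j)-j|\big)+(\|H\|-2)_+\mathbf 1\big(|\nu(\lambda_j)-j|\ge j/2\big).
\]
All moments of $N^{2/3}(\|H\|-2)_+$ are bounded \cite{LR}, and the last event has probability $O(j^{-D})$ for every $D$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:nocoll}
For $\beta=1,2$, almost surely $\cA_i(s)>\cA_{i+1}(s)$ for all $i$ and $s$, and each $V_i$ is locally integrable.
\end{lemma}

\begin{proof}
We use the standard capacity argument. Let $f\in C_c^\infty(\R^2)$. The rescaled stationary Dyson Brownian motion $x(s)$ is reversible, and its martingale parts are independent Brownian motions of variance $2s/\beta$. By the Lyons--Zheng decomposition \cite{LZ}, an increment of $f(x_i(s),x_{i+1}(s))$ is half the difference of a forward and a backward martingale increment. Doob's inequality and the limit $N\to\infty$ give
\[
\E\sup_{0\le s\le\alpha}f(\cA_i(s),\cA_{i+1}(s))^2\le C_\alpha\,\E\big[(f^2+|\nabla f|^2)(\cA_i,\cA_{i+1})\big].
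\]
Take $f(x,y)=\varphi(x)\psi(\log|x-y|/\log\delta)$. Here $\varphi\in C_c^\infty(\R)$ equals one on $[-M,M]$, and $\psi$ is smooth, zero on $(-\infty,\frac12]$ and one on $[1,\infty)$. By its determinantal or Pfaffian formula, the two-point function of the Airy$_\beta$ point process is $O(|x-y|)$ on compact sets. So the right side is
\[
O\Big(\delta+|\log\delta|^{-2}\int_\delta^{\sqrt\delta}\frac{\dif u}u\Big)=O\big(|\log\delta|^{-1}\big).
\]
Letting $\delta\to0$ shows that the two lines almost surely do not meet in $[-M,M]$, for any $M$.

By continuity, on a compact time interval we then have $V_i(s)\le C\sum_l(1+\cA_l(s)^2)^{-1}$ with a finite random constant $C$. This sum has finite expectation, independent of $s$, by \eqref{eq:noloss} and Fatou's lemma. Hence $V_i$ is locally integrable.
\end{proof}

\end{document}
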